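\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Kt}{Kt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\cyc}{\mathrm{cyc}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Rational intersection numbers for all motivated cycles}
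\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field of characteristic $p>0$, and let $L$ be an ample class on $X$. For $\ell\ne p$ and $2i\le d$, the hard Lefschetz theorem provides an isomorphism
\[
L^{d-2i}:H^{2i}(X,\Q_\ell(i))\xrightarrow{\simeq}H^{2d-2i}(X,\Q_\ell(d-i)).
\]
Two algebraic cycles $\alpha,\beta$ of dimension $i$ therefore determine an $\ell$-adic number
\begin{equation}\label{eq.intro}
\int_X\alpha\cup(L^{d-2i})^{-1}\beta .
\end{equation}
We are going to prove that \emph{this number is rational and independent of $\ell$}. The same is true of every number built from algebraic cycles and inverse Lefschetz operators by products, pullbacks and pushforwards. In other words, it is true of all intersection numbers of Andr\'e's motivated cycles \cite{An1}. Over $\bar{\mathbb F}_p$, crystalline cohomology gives the same rational numbers. See Theorem \ref{thm.main} and Corollary \ref{cor.fields}.

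In characteristic $0$ the corresponding statement is immediate, because singular cohomology has rational coefficients. In characteristic $p$ there is no Weil cohomology with rational coefficients, and the expected substitute comes from Kottwitz's paper \cite{Ko}. In order to define $B(\Q,G)$, Kottwitz constructs a Galois gerb over $\Q$, bound by a protorus $\mathbb D_\Q$. Its representations form a Tannakian category $\Kt_\Q$. Scholze \cite[Conjecture 9.5]{Sch} conjectures that varieties over $\bar{\mathbb F}_p$ have a Weil cohomology with values in $\Kt_\Q$, whose localizations at the finite places are $\ell$-adic and crystalline cohomology. Since the unit object of $\Kt_\Q$ has endomorphism ring $\Q$, the conjecture predicts the rationality of \eqref{eq.intro}.

This paper proves that prediction for all smooth projective varieties. It does not prove Scholze's conjecture itself. In particular, it does not show that homological equivalence is independent of $\ell$.

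\subsection{Consequences}
\subsubsection{} Motivated motives over $\bar{\mathbb F}_p$, modulo numerical equivalence, form a semisimple Tannakian category over $\Q$ that is independent of the cohomology used to define it (see Theorem \ref{thm.cyc}).

\subsubsection{} There is a Weil cohomology over $\bar{\mathbb F}_p$ with coefficients in the maximal cyclotomic extension $\Q^{\cyc}$ of $\Q$ that satisfies the weak and hard Lefschetz theorems. It takes values in representations of $\mathbb D_\Q$ (see Theorem \ref{thm.cyc} and Remark \ref{rem.Kt}).

\subsubsection{} The $\ell$-adic realizations of any motive over a number field, in Andr\'e's sense, form a compatible system. More precisely, at almost all places the Frobenius conjugacy class in the motivic Galois group is rational and independent of $\ell$, as predicted in \cite[\S 12]{Se2} (see Theorem \ref{thm.compat}).

\subsubsection{} At almost all places, the reduction of a motivated class on a variety over a number field has rational intersection number with every algebraic cycle on the special fiber (see Corollary \ref{cor.Milne}).

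\subsection{Earlier work}
In characteristic $p$, Andr\'e's theory \cite{An1,An2} uses a coefficient field containing the numbers \eqref{eq.intro}. As far as I know, these were not known even to be algebraic. Katz and Messing \cite{KM} proved rationality for numbers built from algebraic cycles and K\"unneth projectors, and we use their theorem throughout.

The last two consequences above have been studied mainly for abelian varieties. For compatibility see Commelin \cite{Co} and Kisin-Zhou \cite{KZ}. Milne \cite{Mi} conjectured that reductions of Hodge classes on abelian varieties pair rationally with products of divisors. The recent preprint \cite{OA} proves this, at every place of good reduction, by means of Shimura varieties.

Our theorem would follow from the standard conjecture of Lefschetz type, and hence from the strong form of Tate's conjecture. Iakovenko \cite{Ia} deduces Scholze's conjecture from the latter. A proof of Tate's conjecture is claimed in the preprint \cite{Su}. I make no use of it, and I have not been able to follow its Proposition 3.12, where a statement about a completed suspension functor is applied to the uncompleted one.

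\subsection{Discussion of the proof}
We work with all $\ell$ at once, so that motivated intersection numbers form a subring $\cR$ of $\prod_\ell\Q_\ell$. The proof that $\cR=\Q$ has three parts.

\subsubsection{} Let $Y$ have odd dimension $n+1$. Each polarization gives a quadratic form on $H^n(Y)$. Sections \ref{sec.orient}--\ref{sec.Lef} show that the ratio of the discriminants of two such forms lies in $\Q^\times(\cR^\times)^2$. It is essential that the square root again lies in $\cR$.

Here we use convolution on an elliptic curve to compute a determinant of cohomology. The idea goes back to Laumon \cite{La} and Gabber-Loeser \cite{GL}; see also Kr\"amer-Weissauer \cite{KW}. We also use a Frobenius element to separate vanishing from fixed cohomology, as in the work of Deligne, Katz-Messing and Gabber \cite{D1,KM,Ga}.

\subsubsection{} Sections \ref{sec.V} and \ref{sec.end} show that these ratios are plentiful enough to give
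\[
1+u^2\in\Q^\times(\cR^\times)^2\qquad\text{for every }u\in\cR.
\]
Intersection numbers on products are permanents, and, in the spirit of Valiant \cite{V}, we write $1+u^2$ as a permanent whose entries are positive in a suitable sense.

\subsubsection{} It follows that certain $\cR$-points of the circle group are infinitely $2$-divisible modulo rational points. But the quotient of the finite adelic circle by its rational points is profinite, and this forces $\cR=\Q$. We begin with this part, in section \ref{sec.rigid}.

\subsection{Comments on notation}
Until section \ref{sec.appl} the base field is $k=\bar{\mathbb F}_p$, and a \emph{variety} is a smooth projective $k$-scheme of pure dimension. Cycles and divisor classes have rational coefficients. Tate twists are suppressed. We write $M^\chi$ for the $\chi$-isotypic part of a representation $M$, and $\mathbb A_f$ for the finite adeles of $\Q$.

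\section{The ring $\cR$}

\subsection{Review of the cohomology theories}
For $\ell\ne p$ let $H_\ell$ be \'etale cohomology with coefficients in $K_\ell=\Q_\ell$. Let $H_p$ be crystalline cohomology with coefficients in $K_p=W(k)[1/p]$. These are Weil cohomologies (see \cite{GM} for crystalline cycle classes). We need the following results from \cite{D1,KM}.
\begin{itemize}
\item Each $H_\ell$ satisfies the weak and hard Lefschetz theorems.
\item The K\"unneth projectors are given by algebraic cycles independent of $\ell$.
\item The characteristic polynomial of an algebraic correspondence on $H^i_\ell(X)$ has rational coefficients and is independent of $\ell$. In particular this applies to Betti numbers, to Frobenius, and to actions of finite groups.
\end{itemize}
Put $\mathbf K=\prod_\ell K_\ell$ and $H^i(X)=\prod_\ell H^i_\ell(X)$, the products being over all primes. Linear algebra over $\mathbf K$ is done one factor at a time. Thus a module has \emph{rank} $b$ if every factor has dimension $b$, and an element of $\mathbf K$ is invertible if every component is nonzero.

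\subsection{Systems of classes}
A \emph{system} $\cA$ is a collection of $\Q$-subspaces $\cA^i(X)\subset H^{2i}(X)$ that contains the algebraic classes and is stable under external products and algebraic correspondences. A system is then stable under cup product and composition of correspondences. So it gives a $\Q$-linear pseudo-abelian rigid tensor category $\cM_\cA$ of motives, on which $H$ is faithful. We denote a motive and its cohomology by the same symbol.

Let $\cA_{\mot}$ be the smallest system for which all the maps
\[
L^{d-i}:H^i(X)\to H^{2d-i}(X)\qquad(L\text{ ample},\ i\le d=\dim X)
\]
are isomorphisms of motives. Its members will be called \emph{motivated}. The projectors of the Lefschetz decomposition and the Lefschetz involution are motivated. So each of Andr\'e's motivated cycles, for any of the $H_\ell$, is a component of a motivated class in our sense, given by the same formula for all $\ell$.

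Put $\cR=\cA^0_{\mot}(\Spec k)$. This is a $\Q$-subalgebra of $\mathbf K$, and it contains all intersection numbers of motivated classes. Motivated classes are fixed by the twisted crystalline Frobenius, so $\cR\subset\prod_\ell\Q_\ell$.

\begin{theorem}\label{thm.main}
The ring $\cR$ is $\Q$, embedded diagonally.
\end{theorem}

The proof will be completed in subsection \ref{sub.end}.

\section{A rigidity lemma for rings of adeles}\label{sec.rigid}

\begin{lemma}\label{lem.rigid}
Let $R$ be a $\Q$-subalgebra of $\mathbb A_f$. Suppose that every $u\in R$ has the following two properties.
\begin{enumerate}
\item $1+tu\in\Q^\times(R^\times)^2$ for all $t\in\Q$ of sufficiently small absolute value.
\item $1+u^2\in\Q^\times(R^\times)^2$.
\end{enumerate}
Then $R=\Q$.
\end{lemma}

\begin{proof}
For a ring $A$ put $\mathbb U(A)=\{z\in A\otimes\Z[i]:z\bar z=1\}$. For $u\in R$, property (2) lets us define
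\[
c(u)=\frac{1+iu}{1-iu}\in\mathbb U(R).
\]
An element $z\in\mathbb U(R)$ has this form whenever $z+1$ is a unit: take $u=-i(z-1)/(z+1)$.

{\bf Step 1.} We show that $c(u)\in\mathbb U(\Q)\mathbb U(R)^2$. Write $1+u^2=dw^2$ with $d\in\Q^\times$ and $w\in R^\times$. Then $d$ is a local norm from $\Q(i)$ at every finite place. By Hilbert reciprocity and Hasse's norm theorem, $d=z_0\bar z_0$ for some $z_0\in\Q(i)$. The element $(1+iu)/(wz_0)$ lies in $\mathbb U(R)$, and its square is $c(u)\bar z_0/z_0$.

{\bf Step 2.} We show that $c(u)\in\mathbb U(\Q)\mathbb U(R)^N$ for every power $N\ge2$ of $2$. Suppose that $c(u)=rz^N$ with $r\in\mathbb U(\Q)$ and $z\in\mathbb U(R)$. Since $\mathbb U(\Q)$ is dense in the circle, we can find $\rho\in\mathbb U(\Q)$ such that $r\rho^N=c(t)$ with $t\in\Q$ as large as we like. By (1) the element
\[
r(z^N-\rho^N)=c(u)-c(t)=\frac{2i(u-t)}{(1-iu)(1-it)}
\]
is then a unit. Because $N$ is even, $z+\rho$ divides it and is also a unit. So $z/\rho=c(u')$ for some $u'\in R$. Step 1 gives $z\in\mathbb U(\Q)\mathbb U(R)^2$, which proves the statement for $2N$.

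{\bf Step 3.} We show that the $2$-adic component $u_2$ of any $u\in R$ is rational. Since $\Z[i]$ is principal, $\mathbb U(\mathbb A_f)=\mathbb U(\Q)\mathbb U(\hat\Z)$, and the two factors meet in $\mu_4$. We obtain a homomorphism
\[
\mathbb U(\mathbb A_f)/\mathbb U(\Q)=\mathbb U(\hat\Z)/\mu_4\longrightarrow\mathbb U(\Z_2)/\mu_4.
\]
Its target is a pro-$2$ group, so by Step 2 it kills $c(u)$. Therefore $c(u_2)\in\mathbb U(\Q)$, and $u_2\in\Q$.

{\bf Step 4.} It remains to show that $u_2=0$ implies $u=0$. For small $t$ write $1+tu=dw^2$. By Step 3 we have $w_2\in\Q$, and $dw_2^2=1$. So $1+tu$ is a square in $R$. If $u_\ell$ were nonzero, we could choose small $t$ such that $tu_\ell$ has valuation $-1$. Then $1+tu_\ell$ would not be a square.
\end{proof}

\section{Orientations}\label{sec.orient}

A \emph{quadratic motive} is a motivated direct summand $M$ of some $H^n(X)$ with $n$ even, having a well-defined rank $b$, together with a motivated nondegenerate symmetric form $q$ whose inverse $q^{-1}\in M\otimes M$ is motivated. An \emph{orientation} of $M$ is a motivated class
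\[
\gamma\in\det M\subset M^{\otimes b}\qquad\text{such that}\qquad q^{\otimes b}(\gamma,\gamma)\in\Q^\times.
\]
Multiplying $q$ by a nonzero rational number does not affect orientability.

\begin{lemma}\label{lem.orient}
Let $M$ be a quadratic motive.
\begin{enumerate}
\item If $M=M_1\perp M_2$ and two of the three quadratic motives are orientable, so is the third.
\item If $M$ has a motivated isometry $g$ with $\det(g-g^{-1})\in\Q^\times$, then $M$ is orientable.
\item If there is a motivated decomposition $M=M_1\oplus M_2$ with $M_2$ isotropic of rank $b/2$, then $M$ is orientable.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) use exterior product and contraction. In (2) the tensor $\theta=((g-g^{-1})\otimes1)q^{-1}$ is alternating and motivated. The square of the Pfaffian is the determinant, so $\theta^{\wedge b/2}$ is an orientation. In (3) the component of $q^{-1}$ in $M_1\otimes M_2$ is $\sum e_j\otimes f_j$ for dual bases $e_j$, $f_j$. So $e_1\wedge f_1\wedge\dots\wedge e_{b/2}\wedge f_{b/2}$ is motivated, and the Gram determinant of this basis is $(-1)^{b/2}$.
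\end{proof}

\section{The middle cohomology}

\subsection{Goal of this section}
We need the following auxiliary result.

\begin{proposition}\label{prop.middle}
Let $X$ be a variety of even dimension $n$. Then $H^n(X)$, with its intersection form, is orientable.
\end{proposition}

Let $E$ be an elliptic curve with an automorphism $\zeta$ of order $3$ fixing the origin. (A curve with $j=0$ will do, in every characteristic.) Then $E/\zeta\simeq\mathbb P^1$. We write $e\in H^2(E)$ for the class of a point, and $\mathfrak m$ for the ideal $H^{>0}(E)$.

Fix a prime $\ell_0\ne p$. Sheaves will have coefficients in $\bar\Q_{\ell_0}$, and will be used only to compute ranks. A complex is called \emph{constant} if it is a direct sum of shifted constant sheaves.

\subsection{Simple fibrations}
\begin{definition}
Let $T$ be a variety of even dimension $m\ge4$ with an action of a finite group $G$. Let $\chi:G\to\{\pm1\}$ be a character and $\Sigma:T\to E$ a $G$-invariant morphism. We call these data a \emph{simple fibration with center} $c\in E(k)$ if the following conditions hold.
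\begin{enumerate}
\item[(a)] Every critical point of $\Sigma$ has nondegenerate Hessian.
\item[(b)] There is an orthogonal decomposition $H^*(T)^\chi=\Omega\perp N$ of graded $H^*(E)$-modules, with $\Omega$ of rank one in degree $m$ and $N$ free.
\item[(c)] The complex $(R\Sigma_*\bar\Q_{\ell_0})^\chi$ is the sum of a constant complex and a one-dimensional skyscraper at $c$, placed in degree $m$.
\end{enumerate}
\end{definition}

The singular points $\nu$ of the fiber $T_c$ are ordinary double points. Blowing them up, we obtain a variety $Z$ of dimension $m-1$ and maps
\[
Q=\coprod Q_\nu\xrightarrow{\iota}Z\xrightarrow{g}T.
\]
Each $Q_\nu$ is a smooth quadric of dimension $m-2$ with normal bundle $\mathcal O(-1)$. Its cohomology is spanned by the powers of the hyperplane class and by the difference $\delta_\nu\in H^{m-2}(Q_\nu)$ of the two rulings. The class $\delta_\nu$ is killed by the hyperplane class, and $\int\delta_\nu^2=2(-1)^{m/2-1}$.

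Let $I\subset H^*(Z)$ be the span of the classes $[Q_\nu]^j$ for $1\le j\le m-2$. It is nondegenerate for the intersection form, and orthogonal to $g^*H^*(T)$. For $x,y\in N$ we have $\int_Zg^*(xy)=\int_Texy$. Since $N$ is free, the radical of this form is $\mathfrak mN$, which is killed by $g^*$. So $g^*N\simeq N/\mathfrak mN$ is nondegenerate too. We define $J$ by
\begin{equation}\label{eq.J}
H^*(Z)^\chi=g^*N\perp I^\chi\perp J.
\end{equation}

\begin{lemma}\label{lem.simple}
For a simple fibration the following statements hold.
\begin{enumerate}
\item The module $J$ has rank one in degrees $m-2$ and $m$, and vanishes in other degrees. The space $(\bigoplus\Q\delta_\nu)^\chi$ is one-dimensional. A generator $\delta$ satisfies $\int_Q\delta^2\in\Q^\times$ and $\iota_*\delta\in J^m$.
\item Let $\eta\in J^{m-2}$. Then $g_*\eta\in\Omega$ and $\iota^*\eta=a\delta$ for some $a\in\mathbf K$. Moreover
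\[
\int_T(g_*\eta)^2=-2a^2\int_Q\delta^2.
\]
\item If $\Omega$ lies in the image of $g_*$, then the kernel of $g_*$ on $H^{m-2}(Z)^\chi$ is contained in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Katz-Messing we may compute ranks using $\ell_0$. By (b) and (c), the dimension of $H^j(T_c)^\chi$ is that of $(N/\mathfrak mN)^j$, increased by $1$ when $j=m$. By (c) the map $H^j(T)^\chi\to H^j(T_c)^\chi$ is surjective, so its target is pure of weight $j$. The connecting maps in the long exact sequence of the blow-up therefore vanish on $\chi$-parts. We find that $H^0(T_c)=H^0(Z)$, and that
\[
0\to H^j(T_c)^\chi\to H^j(Z)^\chi\to H^j(Q)^\chi\to0
\]
is exact for $j>0$. Comparing with \eqref{eq.J}, we see that $J^m$ has rank one, that the rank of $J^{m-2}$ is the dimension of $(\bigoplus\Q\delta_\nu)^\chi$, and that the other $J^j$ vanish. Now $J^{m-2}$ and $J^m$ are dual to each other, which gives the first two assertions. The intersection form on $\bigoplus\Q\delta_\nu$ is definite, so $\int\delta^2\ne0$. Finally $\iota_*\delta$ is orthogonal to $g^*N$ and to $I$.

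(2) The class $g_*\eta$ is orthogonal to $N$, so it lies in $\Omega$. Since $\eta$ is orthogonal to $[Q_\nu]^{m/2}$, its restriction to $Q_\nu$ is a multiple of $\delta_\nu$, and hence $\iota^*\eta=a\delta$.

Let $\hat T$ be the blow-up of $T$ at the points $\nu$, with exceptional divisors $D_\nu$, and let $j:Z\to\hat T$ be the inclusion. The class $j_*\eta$ is orthogonal to every $[D_\nu]^{m/2}$, so it is the pullback of $g_*\eta$. The divisor $Z+2\sum D_\nu$ is a fiber over $E$, so $j^*[Z]=-2[Q]$. Thus $\int(g_*\eta)^2=\int_Z\eta^2j^*[Z]=-2\int_Q\iota^*\eta^2$.

(3) In \eqref{eq.J}, the map $g_*$ sends $g^*N$ injectively into $N$, kills $I$, and sends $J^{m-2}$ into $\Omega$. By hypothesis the last map is surjective, hence bijective.
\end{proof}

\subsection{The variety $B$}
Let $X$ be connected, of even dimension $n\ge2$. Choose a Lefschetz pencil of hyperplane sections for a very ample class $h$ (see \cite[XVII]{SGA}). Let $A$ be its base locus and $f_0:X'\to\mathbb P^1$ the resulting fibration of the blow-up of $X$ along $A$. Since $n$ is even, the critical points of $f_0$ have nondegenerate Hessian, even when $p=2$.

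Identify $E/\zeta$ with $\mathbb P^1$ in such a way that no branch point is a critical value of $f_0$. Then
\[
B=X'\times_{\mathbb P^1}E
\]
is a smooth divisor of class $h+3e$ in $X\times E$. Let $f:B\to E$ be the projection.

Let $C\subset H^*(X)$ be the sum of the pieces $h^jH^i(X)_{\mathrm{prim}}$ with $i+j\le n-1$. It is a motivated summand, and the form $\int_Xhxy$ on $C$ is nondegenerate with motivated inverse. By the Lefschetz theorems, $C$ maps isomorphically onto the image of $H^*(X')$ in the cohomology of a smooth fiber of $f_0$ (see \cite[XVIII]{SGA}).

Consider the restriction map $H^*(E)\otimes C\to H^*(B)$. The pullback of the intersection form is the tensor product of the forms on $H^*(E)$ and $C$, plus a term that involves only $H^0(E)\otimes C$. It is therefore triangular, with a motivated inverse. So we get a motivated decomposition of $H^*(E)$-modules
\[
H^*(B)=V\perp N_B,\qquad N_B\simeq H^*(E)\otimes C.
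\]

\begin{lemma}\label{lem.B}
\hfill
\begin{enumerate}
\item The complex $Rf_*\bar\Q_{\ell_0}$ is the sum of a constant complex and $P[-n]$, where $P$ is perverse. For every rank one local system $\rho$ on $E$, the cohomology $H^*(E,P\otimes\rho)$ is concentrated in degree $0$. Its dimension $b$ is independent of $\rho$ and divisible by $3$.
\item The module $V$ is concentrated in degree $n$ and has rank $b$. The ample class $L_B=h+e$ preserves $N_B$ and kills $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the decomposition theorem \cite{BBD} to $f_0$. The lisse summands are constant, and their fiber is $C$. The vanishing cycles lie in a single degree, so the other summands have the form $P_0[-n]$, with $P_0$ a semisimple perverse sheaf having no lisse constituent.

Let $P$ be the pullback of $P_0$ to $E$. It has no lisse constituent either. Indeed its lisse part is $\zeta$-stable, and the cover is \'etale over the singular points of $P_0$, so this part comes from a lisse subobject of $P_0$. Therefore $H^{\pm1}(E,P\otimes\rho)=0$. By the Grothendieck-Ogg-Shafarevich formula the Euler characteristic of $P\otimes\rho$ is a sum of local terms, independent of $\rho$, and these come in orbits of three. This proves (1).

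Comparing ranks, we obtain the first statement in (2). To see that $L_B$ preserves $N_B$, we then only need to check that $L_BN_B^{n-2}\subset N_B$. This holds because $hC^j\subset C$ for $j\le n-2$. So $L_B$ preserves $V$ too, and kills it for reasons of degree.
\end{proof}

\subsection{The varieties $T$ and $T\times T$}
Assume that $b>0$. Put $T=B^b$ and $m=nb$, so that $m\ge6$. Define
\[
\Sigma(x_1,\dots,x_b)=\sum f(x_j),\qquad\Sigma_2(x,y)=\Sigma(x)-\Sigma(y)
\]
on $T$ and $T\times T$ respectively.

\begin{lemma}\label{lem.T}
\hfill
\begin{enumerate}
\item $(T,\mathfrak S_b,\sgn,\Sigma)$ is a simple fibration with $\Omega=\det V$.
\item $(T\times T,\mathfrak S_b\times\mathfrak S_b,\sgn\boxtimes\sgn,\Sigma_2)$ is a simple fibration with center $0$, whose rank one summand is $\Omega\otimes\Omega$. Let $N_2$ be its free summand.
\item A motivated class in $N_2$ that is killed by $\mathfrak m$ has the form $e\theta$, with $\theta\in N_2$ motivated.
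\end{enumerate}
\end{lemma}

\begin{proof}
Condition (a) holds because the Hessians are orthogonal sums of nondegenerate forms.

Both maps have the form $s=\sum\pm f(x_j):B^r\to E$. The summand $V^{\otimes r}$ of $H^*(B^r)$ is killed by $\mathfrak m$. Its orthogonal complement is a sum of modules $M_1\otimes\dots\otimes M_r$ in which some $M_j$ is $N_B$. Replace this factor by $C$, and call the result $C'$. The map
\[
H^*(E)\otimes C'\to M_1\otimes\dots\otimes M_r,\qquad\alpha\otimes x\mapsto s^*(\alpha)x
\]
is triangular for the degree in the $j$-th copy of $H^*(E)$, with signs on the diagonal. So it is an isomorphism of motives. Direct summands of free $H^*(E)$-modules are free, and (b) follows. For (3), note that the annihilator of $\mathfrak m$ in $H^*(E)\otimes C'$ is $e\otimes C'$. Take the coefficient of $e$ and project it to $N_2$.

It remains to prove (c). We have $R\Sigma_*\bar\Q_{\ell_0}=(Rf_*\bar\Q_{\ell_0})^{*b}$, where $*$ denotes convolution. The convolution of a constant complex with any complex is constant, and a convolution of skyscrapers is a skyscraper. So both (1) and (2) will follow once we show that
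\[
K=(P^{*b})^{\sgn}
\]
is a one-dimensional skyscraper in degree $0$.

Put $K'=K*[-1]^*DK$, where $D$ is Verdier duality. By the decomposition theorem $K$ and $K'$ are sums of shifted simple perverse sheaves. We have $H^*(E,K\otimes\rho)=\bigwedge^bH^0(E,P\otimes\rho)$ for every $\rho$. So all twists of $K$ and of $K'$ have one-dimensional cohomology, placed in degree $0$. Simple local systems on $E$ have rank one, so neither complex has a lisse summand. Every other simple perverse sheaf on $E$ has nonzero cohomology, concentrated in degree $0$. Thus $K$ and $K'$ are simple perverse sheaves.

The stalk of $K'$ at $t$ is $R\Gamma(E,K\otimes\tau_t^*DK)$, where $\tau_t$ is translation by $-t$. For $t=0$ its $H^0$ is dual to $\End(K)$. So $K'$ maps nontrivially to the skyscraper at $0$, and is therefore equal to it. Suppose that $K$ had generic rank $s_0>0$. For general $t$ the singular sets of $K$ and $\tau_t^*DK$ would be disjoint, and the stalk of $K'$ at $t$ would have Euler characteristic $-2s_0$. This is a contradiction, so $K$ is a skyscraper.
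\end{proof}

\subsection{An orientation of $V$}
\begin{lemma}\label{lem.Vor}
The quadratic motive $V$ is orientable.
\end{lemma}

\begin{proof}
We may assume that $b>0$. We use the notation $Z,g,I,J,Q,\delta$ for $T$, and $Z_2,g_2,I_2$ for $T\times T$. Let $L_T$ be a very ample multiple of the sum of the pullbacks of $L_B$. It preserves $N$. Choose a smooth divisor $T'$ in $|L_T|$ that avoids the critical points of $\Sigma$ and is transverse to $T_c$. Let $\eta$ generate $J^{m-2}$, and write $\iota^*\eta=a\delta$.

{\bf Step 1.} The variety $Z_2$ is the blow-up of $T\times_ET$ at its singular points. Let $\tilde\Delta$ be the $(\sgn\boxtimes\sgn)$-component of the class of the strict transform of the diagonal. Then
\[
g_{2*}\tilde\Delta=\Delta_\Omega+\Delta_N,\qquad\Delta_\Omega\in\Omega\otimes\Omega,\quad\Delta_N\in N_2,
\]
where $\Delta_\Omega=x\otimes x/\int x^2$ for any generator $x$ of $\Omega$. The class $\Delta_N$ is motivated. It is killed by $\mathfrak m$, because $\Sigma_2g_2$ is constant. Write $\Delta_N=e\theta$ as in Lemma \ref{lem.T}(3), and put $\pi=\tilde\Delta-g_2^*\theta$. Then $\pi$ is motivated and
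\[
g_{2*}\pi=\Delta_\Omega.
\]
The diagonal copy $\Delta'$ of $T'$ lies in the smooth locus of $T\times_ET$. We view it as a cycle on $Z_2$ disjoint from the exceptional divisors, and put
\[
\mu=\int_{Z_2}\pi\cdot[\Delta']\in\cR.
\]

{\bf Step 2.} We claim that
\begin{equation}\label{eq.height}
\int_Z\eta^2\,g^*L_T=\mu\int_T(g_*\eta)^2.
\end{equation}
The inclusion $T_c\times T_c\subset T\times_ET$ gives a rational map from $Z\times Z$ to $Z_2$. Let $\Gamma$ be the closure of its graph. It is an equivariant correspondence, and $g_{2*}\Gamma_*=(g\times g)_*$. Therefore
\[
\Gamma_*(\eta\otimes\eta)-\Bigl(\int_T(g_*\eta)^2\Bigr)\pi
\]
is killed by $g_{2*}$. By Step 1 and Lemma \ref{lem.simple}(3) it lies in $I_2$, so it is orthogonal to $[\Delta']$.

Over a neighborhood of $\Delta'$, our rational map is the inclusion of the fiber of $T\times_ET$ over $c$. This fiber meets $\Delta'$ transversally in the diagonal copy of $T'\cap T_c$. So the intersection number of $\Gamma_*(\eta\otimes\eta)$ with $[\Delta']$ is $\int_{T'\cap T_c}\eta^2$, and \eqref{eq.height} follows.

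{\bf Step 3.} For small rational $\epsilon>0$ the invariant class $L=g^*L_T-\epsilon[Q]$ is ample on $Z$. It maps the part of $g^*N\perp I^{\sgn}$ of degree $m-2$ into $g^*N\perp I^{\sgn}$, and so $L\eta\in J^m$. By hard Lefschetz $L\eta$ generates $J^m$, so $\int L\eta^2$ is invertible. On the other hand \eqref{eq.height} and Lemma \ref{lem.simple}(2) give
\[
\int_ZL\eta^2=-(2\mu+\epsilon)\,a^2\int_Q\delta^2.
\]
Thus $a$ is invertible, and we rescale $\eta$ so that $a=1$. Now $L\eta$ and $\iota_*\delta$ both lie in $J^m$. Pairing them with $\eta$, we find that
\[
L\eta=-(2\mu+\epsilon)\,\iota_*\delta.
\]
The right side is motivated, and so is the inverse of $L:H^{m-2}(Z)\to H^m(Z)$. Hence $\eta$ is motivated. By Lemma \ref{lem.simple}(2) the class $g_*\eta\in\det V$ is an orientation.
\end{proof}

\subsection{Proof of Proposition \ref{prop.middle}}
We use induction on $n$, the case $n=0$ being clear. We may assume that $X$ is connected. The automorphism $\zeta$ acts on $B$ and preserves $V$ and $N_B$. On the orthogonal complement of $V^\zeta$ in $V$, the determinant of $\zeta-\zeta^{-1}$ is a power of $3$. So $V^\zeta$ is orientable, by Lemma \ref{lem.Vor} and parts (1) and (2) of Lemma \ref{lem.orient}.

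Next, $(N_B^n)^\zeta=C^n\oplus eC^{n-2}$. The second summand is isotropic, and $C^n$ is dual to $C^{n-2}$. So Lemma \ref{lem.orient}(3) applies, and we conclude that $H^n(B)^\zeta$ is orientable. Up to rational rescaling of the forms, we have
\[
H^n(B)^\zeta=H^n(X')=H^n(X)\perp H^{n-2}(A).
\]
The last summand is orientable by induction, and therefore so is $H^n(X)$. \qed

\section{Lefschetz forms}\label{sec.Lef}

\subsection{Review of monodromy}
Let $Y$ be a connected variety of odd dimension $n+1\ge3$, and let $L$ be very ample. For a smooth member $X$ of $|dL|$ there is a motivated decomposition $H^n(X)=H^n(Y)\perp H^n(X)_{\mathrm{van}}$. We need the following theorem of Deligne and Katz (see \cite[\S4.4]{D1} and \cite[\S2.2]{Ka}), valid in every characteristic. For $\ell\ne p$ and $d$ sufficiently large, the geometric monodromy group of the family of all smooth members of $|dL|$ is Zariski dense in the full orthogonal group of $H^n_\ell(X)_{\mathrm{van}}$.

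\subsection{Orientability of $H^n(Y)$}
Part (2) of the next result is due to Gabber \cite{Ga}. We include it because it comes out of the same argument.

\begin{proposition}\label{prop.Lef}
Let $Y$ be a connected variety of odd dimension $n+1$, let $L$ be ample, and put $q_L(x,y)=\int_YLxy$ for $x,y\in H^n(Y)$.
\begin{enumerate}
\item The quadratic motive $(H^n(Y),q_L)$ is orientable.
\item For almost all $\ell$ the form $q_L$ is unimodular on $H^n(Y,\Z_\ell)/\mathrm{torsion}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $n\ge2$. Suppose that we blow up a point, with exceptional divisor $D$, and replace $L$ by $L-\epsilon D$. This adds to $H^n(Y)$ an orthogonal summand generated by the algebraic class $D^{n/2}$, and it affects neither statement. So we may assume that $H^n(Y)$ has even rank. We may also assume that $L$ is very ample.

Take $d$ large and even. The Euler characteristic of a smooth member $X$ of $|dL|$ is $\int_Yc(Y)\,dL/(1+dL)$, which is even. By Poincar\'e duality $H^n(X)$ has even rank, and hence so does $H^n(X)_{\mathrm{van}}$.

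Descend the family to a finite field and fix $\ell\ne p$. Consider those elements of the arithmetic fundamental group of its base whose eigenvalues on $H^n_\ell(X)_{\mathrm{van}}(n/2)$ differ from $\pm1$ and from their eigenvalues on $H^n_\ell(Y)(n/2)$. They form an open set, stable under conjugation. This set is nonempty, because geometric monodromy acts trivially on $H^n_\ell(Y)$, and a general element of an even special orthogonal group has no eigenvalue $\pm1$. By Chebotarev's theorem it contains the Frobenius element of a closed point.

Let $X$ be the corresponding member, defined over $\mathbb F_q$, and let $g$ be $q^{-n/2}$ times its Frobenius endomorphism. This is an algebraic isometry of $H^n(X)$ preserving both summands. By Katz-Messing its characteristic polynomials on the summands are rational and independent of $\ell$. So $H^n(X)_{\mathrm{van}}$ is orientable by Lemma \ref{lem.orient}(2). Now (1) follows from Proposition \ref{prop.middle} and Lemma \ref{lem.orient}(1).

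The two characteristic polynomials are coprime. So for almost all $\ell$ the unimodular lattice $H^n(X,\Z_\ell)/\mathrm{torsion}$ is the orthogonal sum of its intersections with the two summands. The intersection with $H^n_\ell(Y)$ is $H^n(Y,\Z_\ell)/\mathrm{torsion}$, since the restriction map has torsion-free cokernel by the weak Lefschetz theorem with finite coefficients. This proves (2).
\end{proof}

\section{The ring $\cV$}\label{sec.V}

\subsection{Triples and lowest lines}
A \emph{triple} $(Y,G,\chi)$ consists of a connected variety $Y$, a finite group $G$ acting on it, and a character $\chi:G\to\{\pm1\}$. It is \emph{free} if the action is free. We put $W=H^*(Y)^\chi$. Divisor classes on a triple are always understood to be $G$-invariant.

We say that the triple has a \emph{lowest line} if the first nonzero piece $W^n$ has rank one. We then choose a generator $\omega$ of $W^n$, call $r=\dim Y-n$ the \emph{excess}, and put
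\[
\langle z\rangle=\int_Y\omega^2z
\]
for any cycle $z$ of codimension $r$. By hard Lefschetz, $r\ge0$ and $\langle L^r\rangle$ is invertible for ample $L$. In particular $n$ is even.

Two constructions will be used repeatedly.
\begin{itemize}
\item The product of two triples with lowest lines has a lowest line, generated by $\omega\otimes\omega'$. The excesses add.
\item A free triple of excess $r\ge2$ can be \emph{cut} by an ample class $L$: we replace $Y$ by the preimage of a smooth divisor on $Y/G$ in a very ample multiple of $L$. By weak Lefschetz this is a free triple of excess $r-1$ with the same lowest line.
\end{itemize}

\subsection{Definition of $\cV$}
Let $\cV\subset\mathbf K$ be the set of all ratios $\langle D\rangle/\langle L\rangle$, formed on free triples of excess $1$, with $L$ ample and $D$ any divisor class. Let $\cV^+$ be the subset obtained when $D$ is ample too. Then $\cV^+$ is stable under inversion. Since ampleness is an open condition, for each $u\in\cV$ we have
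\begin{equation}\label{eq.open}
1+tu\in\cV^+\qquad\text{for all sufficiently small }t\in\Q.
\end{equation}
We put $\cS=\Q^\times(\cR^\times)^2$.

\begin{lemma}\label{lem.Vplus}
The set $\cV^+$ is contained in $\cS\cap\mathbb A_f^\times$. Consequently $\cV\subset\cR\cap\mathbb A_f$.
\end{lemma}

\begin{proof}
Consider $x=\langle D\rangle/\langle L\rangle$ with $D$ and $L$ ample. If $\chi$ is trivial, then $n=0$ and $x\in\Q^\times$. Otherwise we have
\[
H^n(Y/\ker\chi)=H^n(Y/G)\perp W^n
\]
for both $q_L$ and $q_D$. By Proposition \ref{prop.Lef}(1), $W^n$ has motivated generators $\gamma$ and $\gamma'$ such that $q_L(\gamma,\gamma)$ and $q_D(\gamma',\gamma')$ lie in $\Q^\times$. Write $\gamma=w\gamma'$. Then
\[
w=q_D(\gamma,\gamma')/q_D(\gamma',\gamma'),\qquad w^{-1}=q_L(\gamma,\gamma')/q_L(\gamma,\gamma)
\]
both lie in $\cR$. So $x=w^2q_D(\gamma',\gamma')/q_L(\gamma,\gamma)$ lies in $\cS$.

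Moreover $x$ is the quotient of the determinants of $q_L^{-1}q_D$ on $H^n(Y/\ker\chi)$ and on $H^n(Y/G)$. By Proposition \ref{prop.Lef}(2) it is a unit at almost all $\ell$. The last assertion follows from \eqref{eq.open}.
\end{proof}

\begin{lemma}\label{lem.ring}
\hfill
\begin{enumerate}
\item The set $\cV$ is a $\Q$-algebra.
\item On a free triple of excess $r\ge1$, with all $L_j$ and $L_j'$ ample, the ratio $\langle L_1'\cdots L_r'\rangle/\langle L_1\cdots L_r\rangle$ is defined and lies in $\cV\cap\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Clearly $\cV$ contains $1$ and is stable under multiplication by $\Q$. Let $u=\langle D\rangle/\langle L\rangle$ and $u'=\langle D'\rangle/\langle L'\rangle$. On the product of the two triples we have
\[
\frac{\langle(D+D')(L+L')\rangle}{\langle(L+L')^2\rangle}=\frac{u+u'}2.
\]
Cutting by $L+L'$, we see that both $\cV$ and $\cV^+$ are stable under arithmetic means. So $\cV$ is a vector space, and $\cV^+$ is stable under harmonic means. The harmonic mean of $1+tu$ and $1-tu$ is $1-t^2u^2$. By \eqref{eq.open} we obtain $u^2\in\cV$, which proves (1).

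(2) Change the factors one at a time, cutting by the other $r-1$. This expresses the ratio as a product of elements of $\cV^+$.
\end{proof}

\subsection{Permanents}
\begin{proposition}\label{prop.perm}
For every $u\in\cV$ we have $1+u^2\in\cS$.
\end{proposition}

\begin{proof}
Write $u=\langle D\rangle/\langle L\rangle$ on a free triple $Y$ of excess $1$. Choose a rational $t>0$ such that $L\pm tD$ are ample, and an integer $s$ with $(s-1)t^2>1$.

Let $(L_{ij})$ be a square matrix of size $s+1$ whose entries are ample classes on $Y$. The classes $M_i=\sum_j\mathrm{pr}_j^*L_{ij}$ are ample on the product triple $Y^{s+1}$, and $\langle\prod_iM_i\rangle$ is the permanent of $(\langle L_{ij}\rangle)$. Compare with the case in which every entry is $L$. By Lemma \ref{lem.ring}(2), the permanent of $(\langle L_{ij}\rangle/\langle L\rangle)$ lies in $\cS$.

So it is enough to write $1+u^2$ as the permanent of a matrix each of whose entries is $x=1+tu$, or $y=1-tu$, or a positive rational number. For this purpose we may treat $u$ as an indeterminate. The polynomials $x^ay^{s-a}$ for $0\le a\le s$ form a basis of the polynomials of degree at most $s$. From the identities
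\[
\sum_a\binom sax^ay^{s-a}=2^s,\qquad\sum_a\binom sa(2a-s)^2x^ay^{s-a}=2^s\bigl(s+s(s-1)t^2u^2\bigr)
\]
we get Bernstein's expansion
\[
1+u^2=2^{-s}\sum_a\binom sa\Bigl(1+\frac{(2a-s)^2-s}{s(s-1)t^2}\Bigr)x^ay^{s-a}.
\]
All its coefficients are strictly positive, by our choice of $s$.

Form a matrix with rows $1,\dots,s$ and columns $0,\dots,s$ as follows. Row $j$ has $x$ in column $j-1$, has $y$ in column $j$, and has $\epsilon$ elsewhere. Let $p_a$ be the permanent of the matrix obtained by deleting column $a$. It has degree at most $s$ in $u$, and it equals $x^ay^{s-a}$ when $\epsilon=0$. So for small rational $\epsilon>0$ the $p_a$ are still a basis, and $1+u^2=\sum c_ap_a$ with positive rational $c_a$. Adjoining the row $(c_0,\dots,c_s)$, we obtain a square matrix with permanent $1+u^2$.
\end{proof}

\section{Comparison of $\cR$ and $\cV$}\label{sec.end}

\subsection{Goal of this section}
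We are going to show that $\cR\subset\cV$. We first pass from divisors to arbitrary cycles, and then recover all inverse Lefschetz operators from lowest lines.

\subsection{Arbitrary cycles}
\begin{lemma}\label{lem.cycles}
Let $(Y,G,\chi)$ be any triple with a lowest line, of excess $r$, and let $L$ be ample. Put
\begin{equation}\label{eq.kappa}
\kappa=\frac{\omega\otimes\omega}{\langle L^r\rangle}\in H^{2n}(Y\times Y).
\end{equation}
\begin{enumerate}
\item For every cycle $z$ of codimension $r$ on $Y$ we have $\langle z\rangle/\langle L^r\rangle\in\cV$.
\item For every cycle $z$ of dimension $n$ on $Y\times Y$ we have $\int\kappa z\in\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the Godeaux-Serre construction \cite[Proposition 15]{Se1}, $G$ acts freely and linearly on a smooth complete intersection $S$ of some dimension $s>n$. Let $h$ be its hyperplane class. Replace $Y,L,z$ by $Y\times S$, $L+h$, $z\times h^s$. This preserves the lowest line, and multiplies the ratio by a nonzero rational number. So we may assume that the triple is free and that $r\ge1$. Since $\omega^2$ is invariant, we may also assume that $z$ comes from $Y/G$.

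Now $z$ is a polynomial in the Chern classes of finitely many vector bundles on $Y/G$. It becomes a polynomial in divisor classes on an iterated flag bundle $F\to Y/G$. Intersecting general hypersurfaces of large degree in $F$, we get a smooth subvariety that is finite and surjective over $Y/G$ (compare \cite{KV}). Indeed, the hypersurfaces of degree $a$ containing a given subvariety of positive dimension have codimension greater than $a$. So for $a\ge\dim Y$ a general one contains no positive-dimensional component of any fiber.

Let $Y'\to Y$ be the resulting finite cover. By the projective bundle formula and weak Lefschetz, $(Y',G,\chi)$ is a free triple with the same lowest line, since $n<\dim Y$. The ratio is unchanged by pullback to $Y'$, and $L$ remains ample. On $Y'$ the class $z$ is a linear combination of products of ample classes. Now apply Lemma \ref{lem.ring}.

(2) If $\chi$ is trivial, then $\kappa$ is algebraic. Suppose that $\chi$ is nontrivial, and let
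\[
G'=\{(g_1,g_2)\in G\times G:\chi(g_1)=\chi(g_2)\}\rtimes\mathfrak S_2
\]
act on $Y\times Y$. Let $\chi'$ be the character that sends $(g_1,g_2)$ to $\chi(g_1)$ and is trivial on $\mathfrak S_2$. The $\chi'$-part of the cohomology consists of the symmetric elements of $(W\otimes H^*(Y)^G)\oplus(H^*(Y)^G\otimes W)$. So it has a lowest line, generated by
\[
\omega'=\omega\otimes1+1\otimes\omega.
\]
We may replace $z$ by its $(\chi\boxtimes\chi)$-component. Then $\int\omega'^2z=2\int(\omega\otimes\omega)z$. Moreover $\int\omega'^2(L\otimes1+1\otimes L)^{2\dim Y-n}$ is a positive rational multiple of $\langle L^r\rangle$, because the cross term vanishes. So (2) follows from (1).
\end{proof}

\subsection{The system $\cA_0$}
Let $\cA_0$ consist of all sums of images of classes \eqref{eq.kappa} under algebraic correspondences. It contains the algebraic classes (take $Y$ to be a point). The external product of two classes \eqref{eq.kappa} is a rational multiple of the class attached to the product triple. So $\cA_0$ is a system. By Lemma \ref{lem.cycles}(2),
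\begin{equation}\label{eq.A0}
\cA_0^0(\Spec k)\subset\cV.
\end{equation}

\begin{proposition}\label{prop.A0}
Let $(Y,G,\chi)$ be any triple, let $L$ be ample, and let $i\le d=\dim Y$. Then the Lefschetz map $L^{d-i}:W^i\to W^{2d-i}$ is an isomorphism in $\cM_{\cA_0}$.
\end{proposition}

\begin{proof}
We may assume that $W\ne0$. Let $W^{i_0}$ be the first nonzero piece, and let $b$ be its rank. We use induction on $i-i_0$, for all triples at once. There is nothing to prove when $i<i_0$.

For $s\ge1$ consider the triple $(Y^s,G^s\rtimes\mathfrak S_s,\chi^{\boxtimes s}\varepsilon)$, polarized by the sum of the pullbacks of $L$. Here $\varepsilon$ is the sign character if $i_0$ is even, and is trivial if $i_0$ is odd. Denote its cohomology by $W^{[s]}$, and use the same notation for the corresponding construction on summands of $W$. Then $W^{[s]}$ vanishes in degrees less than $si_0$, and equals $\bigwedge^sW^{i_0}$ in degree $si_0$.

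Suppose first that $i=i_0$. The module $W^{[b]}$ has lowest line $\det W^{i_0}$, and so it has a class $\kappa$ as in \eqref{eq.kappa}. Contract $b-1$ pairs of factors of $\kappa$ by means of the algebraic form $q(x,y)=\int L^{d-i_0}xy$. By Cramer's rule the result is a nonzero rational multiple of $q^{-1}$. So $q^{-1}$ lies in $\cA_0$, as required.

Now suppose that $i>i_0$. Let $\vartheta$ be the inverse of the Lefschetz map in degree $i_0$, extended by zero to the other degrees. Then $\sum_{j=0}^{d-i_0}L^j\vartheta L^{d-i_0-j}$ is a projector that commutes with $L$, and it splits off the submodule generated by $W^{i_0}$. The inductive hypothesis lets us repeat this on the complement, in every degree less than $i$. We obtain an $L$-stable decomposition
\[
W=W_1\oplus W_2
\]
in $\cM_{\cA_0}$, such that all Lefschetz maps of $W_1$ are isomorphisms, and $W_2$ is concentrated in degrees $i,\dots,2d-i$. It remains to invert $\lambda_2=L^{d-i}:W_2^i\to W_2^{2d-i}$.

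The module $W^{[b+1]}$ vanishes in degrees at most $(b+1)i_0$. So the inductive hypothesis applies to its Lefschetz map in degree $bi_0+i$. This map is therefore an isomorphism on the $L$-stable direct summand $W_1^{[b]}\otimes W_2$. On that summand it is a binomial coefficient times
\[
\lambda_1\otimes\lambda_2:\det W^{i_0}\otimes W_2^i\to\det W^{2d-i_0}\otimes W_2^{2d-i},
\]
where $\lambda_1$ is the Lefschetz map on the lowest line of $W^{[b]}$. Since $\lambda_1$ is an isomorphism between objects of rank one, $\lambda_2$ is an isomorphism too: its inverse is the partial trace of the inverse of $1\otimes\lambda_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}\label{sub.end}
Taking $G$ trivial in Proposition \ref{prop.A0}, we see that $\cA_{\mot}\subset\cA_0$. So $\cR\subset\cV$ by \eqref{eq.A0}. Lemma \ref{lem.Vplus} then shows that $\cR=\cV\subset\mathbb A_f$. The first hypothesis of Lemma \ref{lem.rigid} holds by \eqref{eq.open} and Lemma \ref{lem.Vplus}, and the second holds by Proposition \ref{prop.perm}. Therefore $\cR=\Q$. \qed

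\section{Applications}\label{sec.appl}

\subsection{Specialization}
Over any field, a motivated class on $X$ in the sense of \cite{An1} is a finite sum of classes
\begin{equation}\label{eq.pres}
\mathrm{pr}_{X*}(\alpha\cup*\beta),
\end{equation}
where $\alpha$ and $\beta$ are algebraic cycles on some $X\times Y$, and $*$ is the Lefschetz involution for a product polarization. Such an expression defines a class in every $\ell$-adic cohomology. When the varieties and polarizations involved have good reduction, smooth proper base change carries these classes to those defined by the reduced expression.

\begin{corollary}\label{cor.fields}
Over any algebraically closed field of characteristic $p$, the intersection numbers of classes \eqref{eq.pres} are rational and independent of $\ell\ne p$. In particular this holds for the numbers \eqref{eq.intro}.
\end{corollary}

\begin{proof}
Spread the data out over a scheme of finite type over $k$, specialize to a closed point, and apply Theorem \ref{thm.main}.
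\end{proof}

\begin{corollary}\label{cor.Milne}
Let $\xi$ be a motivated class on a smooth projective variety $X$ over a number field. For all but finitely many finite places $v$ the following holds. For every algebraic cycle $z$ of complementary dimension on the geometric special fiber at $v$, the intersection number of $z$ with the specialization of $\xi$ is rational and independent of $\ell$, for $\ell$ prime to $v$.
\end{corollary}

\begin{proof}
Exclude the places at which the data in an expression \eqref{eq.pres} for $\xi$ have bad reduction, and apply Theorem \ref{thm.main}.
\end{proof}

\subsection{Motives over $\bar{\mathbb F}_p$}
Change the signs in the commutativity constraint of $\cM_{\cA_{\mot}}$ in the usual way, so that categorical traces become ordinary traces on cohomology. A morphism $a$ is \emph{numerically trivial} if $\tr(a'a)=0$ for every $a'$ in the opposite direction. By Theorem \ref{thm.main} these traces are rational, and can be computed in any single $H_\ell$. So we get the same quotient by the numerically trivial morphisms, whichever of the theories $H_\ell$ we start from. Let $\bar\cM$ be the pseudo-abelian envelope of this quotient.

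\begin{theorem}\label{thm.cyc}
\hfill
\begin{enumerate}
\item The category $\bar\cM$ is semisimple and Tannakian over $\Q$.
\item There is a Weil cohomology $H_{\cyc}$ for varieties over $k$, with coefficients in $\Q^{\cyc}$, that satisfies the weak and hard Lefschetz theorems. Motivated correspondences act on it, with the same traces in each degree as on every $H_\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We follow Jannsen \cite{J}. Fix $\ell$ and two objects $M,M'$. Choose morphisms $a_1,\dots,a_s:M'\to M$ whose realizations span those of all such morphisms over $K_\ell$. Then $a\mapsto(\tr(a_ja))_j$ embeds the morphisms $M\to M'$, modulo numerically trivial ones, into $\Q^s$. So the morphism spaces in $\bar\cM$ are finite-dimensional.

If some power of an endomorphism $a$ is numerically trivial, then $\tr(a^j)=0$ for all large $j$, and hence $\tr(a)=0$. It follows that endomorphism algebras in $\bar\cM$ have no nonzero nilpotent ideals, so $\bar\cM$ is semisimple abelian. The unit object has endomorphism ring $\Q$, and dimensions are nonnegative integers. By Deligne's criterion \cite[Theorem 7.1]{D2} the category is Tannakian.

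(2) The category $\bar\cM$ is an increasing union of a sequence of finitely generated Tannakian subcategories $\bar\cM_j$. The extensions to $\bar\cM_{j+1}$ of a given $\Q^{\cyc}$-valued fiber functor on $\bar\cM_j$ form an algebraic gerb over $\Q^{\cyc}$. This field has dimension at most $1$, and by Springer's theorem \cite[Theorem 3.5]{Sp} every algebraic gerb over such a field of characteristic $0$ is neutral. So $\bar\cM$ has a fiber functor over $\Q^{\cyc}$. Applying it to the graded motives of varieties, we obtain $H_{\cyc}$.

The fiber functor preserves traces, and hard Lefschetz already holds in $\cM_{\cA_{\mot}}$. So does weak Lefschetz. Indeed, for a smooth hyperplane section $\iota$ and $i<d$, the formula $L^{d-i}=\iota_*L^{d-i-1}\iota^*$ gives a motivated left inverse to $\iota^*$ in degree $i$.
\end{proof}

\begin{remark}\label{rem.Kt}
Let $\alpha$ be a $q$-Weil number lying in a totally imaginary Galois number field $K$. The family $(-\log_q\|\alpha\|_v)_v$ is rational at the finite places, integral at the infinite ones, and has sum zero. So it lies in the subgroup $\Br^*(K)$ of $X^*(\mathbb D_\Q)$ described in \cite[\S10]{Ko}. The generalized eigenspaces of Frobenius therefore define an action of $\mathbb D_\Q$ on $H_{\cyc}$, compatible with products and motivated correspondences.

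By \cite{Ia} the Kottwitz gerb is neutral over $\Q^{\cyc}$. Thus $H_{\cyc}$ takes values in the extension of scalars of $\Kt_\Q$ to $\Q^{\cyc}$. This falls short of Scholze's conjecture in two ways: the coefficients are enlarged, and the comparison isomorphisms are replaced by equalities of traces.
\end{remark}

\subsection{Motives over number fields}
Let $F\subset\mathbb C$ be a number field, and let $M$ be a motive over $F$ in the sense of \cite{An1}. The Betti realization identifies the tensor category generated by $M$ with the representations of a reductive $\Q$-group $G_M$, not necessarily connected. The $\ell$-adic realizations give homomorphisms
\[
\rho_\ell:\Gal(\bar F/F)\to G_M(\Q_\ell).
\]
We write $[G_M]$ for the spectrum of the algebra of class functions on $G_M$.

\begin{theorem}\label{thm.compat}
For all but finitely many finite places $v$ of $F$ there exists $\gamma_v\in[G_M](\Q)$ with the following property. For every $\ell$ prime to $v$, the homomorphism $\rho_\ell$ is unramified at $v$, and the image in $[G_M](\Q_\ell)$ of a geometric Frobenius element at $v$ is $\gamma_v$. In particular, the characteristic polynomial of Frobenius on the $\ell$-adic realization of $M$ has rational coefficients and is independent of $\ell$.
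\end{theorem}

\begin{proof}
Because $G_M$ is reductive, its algebra of class functions is finitely generated. It is spanned by the functions $g\mapsto\tr(ag\mid N)$, where $N$ is a representation and $a\in\End_{G_M}(N)$. Choose finitely many such functions that generate it. We may assume that each $N$ is a summand of some $H^i(X)(j)$, so that $a$ is a motivated correspondence on $X$.

Exclude the places where these varieties, the data \eqref{eq.pres} for these correspondences, or the varieties underlying $M$ have bad reduction. At any other place $v$, with residue field $\mathbb F_q$, the value of our function on Frobenius is $q^{-j}$ times the trace on $H^i_\ell$ of the composite of the reduction of $a$ with the Frobenius endomorphism. This trace is an intersection number of motivated classes over $\bar{\mathbb F}_q$. By Theorem \ref{thm.main} it is rational and independent of $\ell$.
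\end{proof}

\end{document}
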